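# Energy-conserving Euler flows for vortex-sheet data of arbitrary sign

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Euler equations on $\mathbb R^2$ when the initial vorticity is a finite measure of arbitrary sign and the initial velocity is square integrable up to a radial tail. We construct a global weak solution whose vorticity remains a bounded measure, which satisfies the energy inequality, and which conserves energy at all times with at most one exception. Admissible solutions are unique up to a time $T_*$ and branch immediately afterwards. If the initial vorticity charges a rectifiable curve, or any set of upper box dimension less than two, then $T_*=0$. Such data have infinitely many exactly energy-conserving solutions with integrable vorticity for $t>0$.

## 1. Introduction

Let $H$ be the space of divergence-free fields in $L^2(\mathbb R^2)$, and let $\sigma$ be the velocity field of a radial vorticity in $C_c^\infty$. We write $\|\cdot\|_1$ for both the $L^1$ norm and the total variation. Throughout,
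$$u_0\in\sigma+H,\qquad \omega_0=\operatorname{curl}u_0\ \text{ is a finite signed measure},\qquad M=\|\omega_0\|_1 .$$
This includes the Biot–Savart velocity of every compactly supported measure in $H^{-1}$.

We measure energy relative to the datum. Fix a radial $\chi\in C_c^\infty$ equal to $1$ near the origin, put $\chi_L=\chi(\cdot/L)$, and set
$$E(a)=\lim_{L\to\infty}\int\chi_L\,(|a|^2-|u_0|^2)\,dx$$
when the limit exists. For fields in $L^2$ this is $\|a\|_2^2-\|u_0\|_2^2$.

A **vortex-sheet solution** is a weakly continuous map $u:[0,\infty)\to\sigma+H$ with $u(0)=u_0$ which solves the Euler equations in distributions, and whose vorticity $\omega$ has $\|\omega(t)\|_1$ locally bounded and tending to $M$ as $t\to0$. It is then a classical weak solution in the sense of DiPerna–Majda [DM], and $E(u(t))$ exists for all $t$; see (2.1) and (2.2). It is **admissible** if $E(u(t))\le0$ for every $t$.

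### Previous results

Delort [De], complemented by Vecchi–Wu [VW], proved global existence when the singular part of $\omega_0$ has a sign. Li [Li] removed the sign condition. For compactly supported $\omega_0$ and any $\varepsilon>0$, he constructed a vortex-sheet solution with
$$\sup_{t\ge0}\|\omega(t)\|_1\le M+\varepsilon. \tag{1.1}$$
His solution has $u-\sigma\in C([0,\infty);L^2)$ and $\omega\in C((0,\infty);L^1)$, and it is smooth after some time. The energy inequality is the first open problem listed in [Li].

Demmel and Wiedemann [DW] constructed admissible solutions for every $L^2$ datum on the torus. They obtain energy equality at almost every time, but no vorticity bound and no monotonicity of the energy at all times.

Infinitely many admissible solutions were known for the flat sheet [Sz] and for particular power-law vortices [Me]. They were also known, locally in time, for closed $C^{5,\alpha}$ sheets with $C^{4,\alpha}$ strength [MS]. These works do not show that the vorticity remains a measure.

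Non-uniqueness with $L^p$ vorticity is known for specially constructed data [BCK, Ch, Co, HQSZ]. In the other direction, admissible solutions are unique for Baire-generic $L^2$ data [Ga].

### New results

**Theorem A.** *For every $u_0$ and $\varepsilon>0$ there is an admissible vortex-sheet solution which satisfies (1.1) and has $E(u(t))=0$ for all $t\ge0$ with at most one exception. There is also a vortex-sheet solution which satisfies (1.1) and $E(u(t))\le E(u(s))$ for all $0\le s\le t$.*

**Theorem B.** *For every $u_0$ there is $T_*\in[0,\infty]$ with the following properties.*

*(a) All admissible vortex-sheet solutions coincide for $t\le T_*$. For $t<T_*$ they satisfy $E(u(t))=0$ and $\|\omega(t)\|_1\le M$, and $\|u^\nu(t)-u(t)\|_2\to0$ as $\nu\to0$. Here $u^\nu$ is the Navier–Stokes solution with viscosity $\nu$ and datum $u_0$.*

*(b) Let $T_*<\infty$ and $\varepsilon>0$. Of each of the following two kinds there are infinitely many admissible vortex-sheet solutions satisfying (1.1), $u-\sigma\in C((T_*,\infty);L^2)$ and $\omega\in C((T_*,\infty);L^1)$:*

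- *(i) $E(u(t))=0$ for all $t>T_*$;*
- *(ii) $E(u(t))$ vanishes on some interval $(T_*,T_1]$ and is non-increasing on $(T_*,\infty)$, and $u$ is a smooth Euler flow for $t\ge T_*+\varepsilon$.*

**Theorem C.** *Suppose that there are $A,c>0$ such that every Lipschitz field $a\in\sigma+H$ satisfies*
$$\|u_0-a\|_2\ge c\,(1+\|\nabla a\|_\infty)^{-A}. \tag{1.2}$$
*Then $T_*=0$. Condition (1.2) holds if $\liminf_{r\to0}r^{-\gamma}|\omega_0(B_r(x_0))|>0$ for some $x_0$ and some $\gamma\in(0,2)$. In particular, it holds whenever $|\omega_0|$ charges a rectifiable curve, or any compact set of upper box dimension less than $2$.*

The exceptional time in Theorem A can only be $T_*$. By Theorem B(a), it occurs only if it is forced on every admissible vortex-sheet solution. For the data in Theorem C it does not occur. For those data, the solutions of kind (ii) have all the properties in Li's theorem together with non-increasing energy.

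Li's conclusions cannot be combined with admissibility for all data. If $u_0\in\sigma+H^4$ has compactly supported vorticity and is not $C^\infty$, weak–strong uniqueness forces an admissible solution to be the classical one, which never becomes $C^\infty$. Remark 9 recovers Li's conclusions for all our data with $E\le\varepsilon$. We do not obtain $\varepsilon=0$ in (1.1) after $T_*$, and we do not know whether the exceptional time ever occurs.

### Method

From [BCK] and [Li] we take the idea of cancelling a Reynolds stress on time average with one small travelling structure. From [DW] we take the idea of gaining spare energy by restarting and averaging subsolutions. We use no theorem from these papers. There are three new ingredients.

1. Thin elliptical jets remove a stress of size $\delta$ with an energy excess $g\le\delta$, at a vorticity cost of order $\delta/\sqrt g$. Elongated travelling blocks were used for other purposes in [BCV, CL].
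2. A weighted family of stopping times produces spare energy $g\gg\delta^2$, which is exactly what the jets require.
3. A feedback control extracts energy from any datum satisfying (1.2).

## 2. Subsolutions

Identify $\mathbb R^2$ with $\mathbb C$. Put $\partial=\frac12(\partial_1-i\partial_2)$, $\bar\partial=\frac12(\partial_1+i\partial_2)$, $\langle f,g\rangle=\operatorname{Re}\int f\bar g$ and $\tau_yf=f(\cdot-y)$. For a vector field $a$ with complex square $a^2$,
$$2\partial a=\operatorname{div}a+i\operatorname{curl}a,\qquad \operatorname{div}(a\otimes a)=\partial(a^2)+\tfrac12\nabla|a|^2 .$$
The Euler equations thus read $\partial_tu+\mathbb P\partial(u^2)=0$, where $\mathbb P$ is the Leray projector. We always write $v=u-\sigma$ and $\omega=\operatorname{curl}u$, and likewise for $\tilde u$, $u_n$ and so on.

A **subsolution** on an interval $I$ is a pair $(u,R)$ where $v:I\to H$ is weakly continuous and $R$ is a weak-$*$ measurable family of complex measures. We require that $\|R\|_1$ and $\|\omega\|_1$ be locally bounded, that $E(u(t))$ exist for some $t$, and that $\partial_tu+\mathbb P\partial(u^2+R)=0$. The last condition means
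$$\frac d{dt}\langle v,\phi\rangle=\langle u^2+R,\bar\partial\phi\rangle \tag{2.1}$$
for divergence-free $\phi\in C_c^\infty$. Since $u^2\in L^1+L^2$, it extends to $\phi\in H\cap H^3$. The **total energy** is
$$\mathcal E=E(u)+\|R\|_1 .$$
Statements involving $R$ or $\mathcal E$ are meant for almost every $t$.

We have $E(u)=\|v\|_2^2-\|v_0\|_2^2+2\lim_L\langle v-v_0,\chi_L\sigma\rangle$. The field $\chi_L\sigma$ is divergence-free, and $\bar\partial(\chi_L\sigma)\to\bar\partial\sigma$ in $L^2\cap L^\infty$. Testing (2.1) with it shows that $E(u(t))$ exists for every $t$, and that $E(u)-\|v\|_2^2$ is locally Lipschitz with
$$\frac d{dt}\big(E(u)-\|v\|_2^2\big)=2\langle u^2+R,\bar\partial\sigma\rangle=O\big(1+\|v\|_2^2+\|R\|_1\big). \tag{2.2}$$
Two consequences will be used freely.

- $E(u(t))$ is lower semicontinuous, and it is continuous exactly where $v$ is strongly continuous.
- By Gronwall's lemma, an upper bound on $\mathcal E$ bounds $\|v\|_2^2+\|R\|_1$ on bounded time intervals, in terms of $\|v\|_2$ and $E(u)$ at one time.

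We also need the relative energy identity (cf. [BDS]). Let $w-\sigma$ be Lipschitz in time with values in $H\cap H^3$. Put $F=\partial_tw+\mathbb P\partial(w^2)$ and $z=u-w$. Then
$$\frac d{dt}\big(\|z\|_2^2-E(u)\big)=-2\langle z^2+R,\bar\partial w\rangle-2\langle z,F\rangle. \tag{2.3}$$
Indeed, by (2.1) and (2.2) the left side equals $-2\langle u^2+R,\bar\partial w\rangle-2\langle z,\partial_tw\rangle$. Integration by parts gives $\langle2zw,\bar\partial w\rangle=\langle z,\partial(w^2)\rangle$ and $\langle w^2,\bar\partial w\rangle=0$.

Call $a\in\sigma+H$ **smooth** if $a-\sigma\in H^k$ for all $k$ and $\operatorname{curl}a\in L^1$. We use the classical two-dimensional theory [MB] in the following form. Let the datum be smooth, and let $R$ be piecewise smooth in time with values in $C_c^\infty$. Then $\partial_tu+\mathbb P\partial(u^2+R)=0$ has a solution in $\sigma+C_tH^k$ for all $k$, globally in both time directions. Its vorticity is transported with source $-\operatorname{curl}\partial R$. By (2.3) with $w=u$,
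$$\frac d{dt}E(u)=2\langle R,\bar\partial u\rangle. \tag{2.4}$$
When $R=0$ we call it the *classical solution*.

**Lemma 1 (mixing).** *Let $(u_k,R_k)$ be subsolutions on $[0,\infty)$ with $u_k(0)=u_0$ and $\mathcal E_k\le0$. Let $\theta_k\ge0$ have sum $1$, with $\sum\theta_k\|\omega_k\|_1$ locally bounded. Then $u=\sum\theta_ku_k$ and $R=\sum\theta_k(R_k+(u_k-u)^2)$ form a subsolution, and*
$$E(u)=\sum\theta_k\big(E(u_k)-\|u_k-u\|_2^2\big),\qquad \mathcal E\le\sum\theta_k\mathcal E_k .$$

*Proof.* We have $u^2+R=\sum\theta_k(u_k^2+R_k)$. So (2.1) holds, and (2.2) gives $E(u)-\|v\|_2^2=\sum\theta_k(E(u_k)-\|v_k\|_2^2)$. This is the stated identity. The bound on $\mathcal E$ follows from the triangle inequality. ∎

**Lemma 2 (compactness).** *Let $(u_n,R_n)$ be subsolutions on $[t_0,\infty)$ with $\|u_n(t_0)-a\|_2\to0$ and $E(u_n(t_0))\to E(a)$. Suppose that $\mathcal E_n\le E(a)+o(1)$ uniformly and that $\|\omega_n(t)\|_1\le m(t)$, with $m$ locally bounded. Then a subsequence converges weakly at every time to a subsolution $(u,R)$ with $\mathcal E\le E(a)$ and $\|\omega\|_1\le m$. Moreover, for every $t$,*
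$$E(u_n(t))-\|u_n(t)-u(t)\|_2^2\to E(u(t)). \tag{2.5}$$

*Proof.* The a priori bound, (2.1) and Arzelà–Ascoli give $u$. Let $R$ be a weak-$*$ limit of $R_n'=(u_n-u)^2+R_n$ in the dual of $L^1_tC_0$, on bounded time intervals. Since $u_n^2+R_n=u^2+2u(u_n-u)+R_n'$, we can pass to the limit in (2.1) and (2.2). Thus $(u,R)$ is a subsolution and $E(u_n)-\|v_n\|_2^2\to E(u)-\|v\|_2^2$, which is equivalent to (2.5). Finally,
$$\|R_n'\|_1\le\mathcal E_n-E(u_n)+\|u_n-u\|_2^2 .$$
Integrating over any time interval and passing to the limit gives $\|R\|_1\le E(a)-E(u)$. ∎

### Mollification

Fix a radial $\rho\in C_c^\infty(B_1)$ with $\rho\ge0$ and $\int\rho=1$. Put $\rho_\ell=\ell^{-2}\rho(\cdot/\ell)$ and $c_\rho=\frac14\int|x|^2\rho$. As in [Li], we correct the second moment:
$$G_\ell=\rho_\ell-c_\rho\ell^2\Delta\rho\quad(0<\ell\le1),\qquad G_0=\delta_0 .$$
The function $k(x)=x/(\pi\bar x)$ is bounded, is biharmonic away from $0$, and satisfies $\partial^2k=\delta_0$. The mean value formula gives $k*\rho_\ell=k+c_\rho\ell^2\Delta k$ for $|x|>\ell$, and $k*\Delta\rho=\Delta k$ for $|x|>1$. Hence $\Psi_\ell=k-k*G_\ell$ is supported in $\overline{B_1}$ and bounded by $C\min(1,\ell^2|x|^{-2})$. Therefore
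$$\partial^2\Psi_\ell=\delta_0-G_\ell,\qquad\|\Psi_\ell\|_1\le C\ell. \tag{2.6}$$
For any radial signed measure $G$ on $\overline{B_1}$ with integral $1$,
$$G*(u^2)-(G*u)^2=\tfrac12\iint(\tau_yu-\tau_{y'}u)^2\,G(dy)G(dy'), \tag{2.7}$$
$$E(u)-E(G*u)=\tfrac12\iint\|\tau_yu-\tau_{y'}u\|_2^2\,G(dy)G(dy'). \tag{2.8}$$
The second formula follows from the analogue of the first for $|u|^2$, because $\int(G*\chi_L-\chi_L)|u|^2\to0$.

Call a subsolution **regular** on $I$ if $v\in C(I;L^2)$, $\omega\in C(I;L^1)$, $R(t)\in L^1$, and $\|\tau_yR(t)-R(t)\|_1\to0$ as $y\to0$, locally uniformly in $t$.

**Lemma 3.** *Let $(u,R)$ be a subsolution on $I$. Let $\{\psi_j\}$ be a locally finite Lipschitz partition of unity on $I$, let $\ell_j\in[0,1]$, and put $G=\sum\psi_j(t)G_{\ell_j}$. Then $\tilde u=G*u$ is a subsolution with a stress $\tilde R$ such that*
$$\tilde{\mathcal E}\le\mathcal E+C\sum(\psi_j+|\psi_j'|)\ell_j,\qquad\|\tilde\omega\|_1\le\|\omega\|_1+C\sum\psi_j\ell_j .$$
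*Here $C$ depends only on $\sigma$ and on a bound for $\|v\|_2+\|R\|_1+\|\omega\|_1$ at the given time. If all $\ell_j$ are positive, then $(\tilde u,\tilde R)$ is regular and each $\tilde u(t)$ is smooth.*

*Proof.* By (2.6), $G_\ell*u=u-\partial(\Psi_\ell*\partial u)$, where $\partial u=i\omega/2$. Since $\sum\psi_j'=0$, we may take
$$\tilde R=G*R+\big(G*(u^2)-\tilde u^2\big)+\sum\psi_j'\,\Psi_{\ell_j}*\partial u .$$
The negative part of $G$ has mass at most $C\sum\psi_j\ell_j^2$. The two bounds follow from (2.6)–(2.8).

Suppose all $\ell_j$ are positive. Then $\Psi_{\ell_j}-\Psi_{\ell_k}\in C_c^\infty$, and derivatives of (2.7) can be put on the kernels. So $\tilde R$ is locally bounded in $W^{2,1}$. Hence $\partial_t\tilde u$ is locally bounded in $L^2$, and $\partial_t\tilde\omega=-\tilde u\cdot\nabla\tilde\omega-\operatorname{curl}\partial\tilde R$ is locally bounded in $L^1$. ∎

**Corollary 4.** *Let $(u,R)$ be a subsolution on $[0,\infty)$ and let $T\ge0$. It can be modified on $(T,\infty)$ in either of two ways, remaining a subsolution on $[0,\infty)$.*

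- ***Restarting.*** *For $t>T$, $\tilde{\mathcal E}\le E(u(T))$ and $\|\tilde\omega\|_1\le\|\omega(T)\|_1$.*
- ***Smoothing with tolerance $\gamma$.*** *Let $\gamma$ be positive and locally bounded away from zero on $(T,\infty)$. Then on $(T,\infty)$ the new subsolution is regular, has smooth values, and satisfies $\tilde{\mathcal E}\le\mathcal E+\gamma$ and $\|\tilde\omega\|_1\le\|\omega\|_1+\gamma$. If $v\in C((T,\infty);L^2)$, then also $|E(\tilde u)-E(u)|\le\gamma$.*

*Proof.* To restart, apply Lemma 2 to the classical solutions with data $\rho_{1/n}*u(T)$. Their energies converge to $E(u(T))$ by (2.8).

To smooth, apply Lemma 3 with $\psi_j\in C_c^\infty((T,\infty))$ and with $\ell_j>0$ tending to zero sufficiently fast. Then $\|\tilde v\|_2$ and $\|\tilde R\|_1$ stay bounded and $\tilde u(t)-u(t)\rightharpoonup0$ as $t\downarrow T$. So the two pieces join. The last assertion follows from (2.8), since translations converge uniformly on compact subsets of $L^2$. ∎

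## 3. Convex integration with sharp energy

Put $\|w\|_*=\|w\|_2+\|w\|_{3/2}+\|\operatorname{curl}w\|_1$. Then $\|\mathbb PF\|_*\le C\|F\|_{W^{1,1}}$. Since $\sigma\in L^3$, for $w\in L^2\cap L^{3/2}$ we have $uw\in L^1$ and
$$E(u+w)=E(u)+2\langle u,w\rangle+\|w\|_2^2. \tag{3.1}$$
If $J$ is compact and $v\in C(J;L^2)$, then
$$\sup_{t\in J}\|u(t)w\|_1\to0\quad\text{as }\|w\|_{3/2}\to0\text{ with }\|w\|_2\text{ bounded}. \tag{3.2}$$
To see this, split $u(t)$ into a part bounded in $L^3$ and a part small in $L^2$, uniformly in $t$.

**Lemma 5 (jets).** *Let $(u,R)$ be a regular subsolution on an open interval $I$. Let $\delta,\kappa,\eta$ be positive continuous functions on $I$ with $\kappa\le1$ and $\|R\|_1\le\delta$. There is a regular subsolution $(u+w,R')$ with*
$$\|R'\|_1\le\kappa\delta,\qquad\|w\|_2^2\le(1+\kappa)\delta,\qquad\|\operatorname{curl}w\|_1\le C\sqrt{\delta/\kappa},\qquad\|w\|_{3/2}+\|uw\|_1\le\eta,$$
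*where $C$ is an absolute constant.*

*Proof.* Cut $I$ into a locally finite family of compact intervals on which $\delta,\kappa,\eta$ are nearly constant. It suffices to treat one such interval $J$, with constant $\delta,\kappa,\eta$, provided that $w$ vanishes at its endpoints. Let $\mu=\kappa/C_0$, where $C_0$ is a large absolute constant.

*Step 1: the profile.* Let $D$ be the centred ellipse of area $1$ with semi-axes $a,b$ along $x_1,x_2$, where $b/(a+b)=\mu$. Inside $D$, the Newtonian potential of $1_D$ equals $(bx_1^2+ax_2^2)/(2(a+b))$ up to a constant [La, §159].

Regard $1_D$ as a horizontal vector field and put $W_0=\mathbb P1_D$. Then $W_0=1-\mu$ in $D$, so $\|W_0\|_2^2=\langle W_0,1_D\rangle=1-\mu$. Consequently
$$\|W_0^2-1_D\|_1=1-(1-\mu)^2+\mu(1-\mu)\le3\mu,\qquad\|\operatorname{curl}W_0\|_1=4a\le3\mu^{-1/2}.$$
Mollifying $1_D$ slightly gives an even function $f\in C_c^\infty$, with $f\ge0$ and $\int f=1$, such that $W=\mathbb Pf$ satisfies
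$$\|W\|_2\le1,\qquad\|W^2-f\|_1\le4\mu,\qquad\|\operatorname{curl}W\|_1\le3\mu^{-1/2}. \tag{3.3}$$
Also fix a nonnegative $\beta\in C_c^\infty((0,1))$ with $\int\beta^2=1$ and $\beta^2\le1+\mu$.

*Step 2: discretisation.* Choose $q\in(0,1]$ such that $\|\tau_yR-R\|_1\le\mu\delta$ on $J$ whenever $|y|\le2q$. Put
$$l=\mu q,\qquad h=\mu l/(1+\|\beta'\|_\infty).$$
Let $\Pi$ denote averaging over the squares of a grid of side $q$. Then $\|R-\Pi R\|_1\le4\mu\delta$ and $\|R-\rho_h*R\|_1\le\mu\delta$.

Divide $J$ into cells of equal length $\vartheta$, which will be sent to zero last. Fix a cell and write $[\,\cdot\,]$ for the time average over it. Keep finitely many grid squares on which $[\Pi R]\ne0$, so that the others carry mass at most $\mu\delta$. Subdivide the kept squares into squares $U_j$ of diameter at most $\mu h$, with centres $x_j$. Write
$$\int_{U_j}[\Pi R]=\delta p_j\xi_j^2,\qquad p_j>0,\quad|\xi_j|=1,$$
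using the same $\xi_j$ throughout each grid square. Since $\sum p_j\le1$, the cell contains disjoint time slots of lengths $p_j\vartheta$.

On slot $j$, with rescaled time $s\in[0,1]$, put
$$\xi=\xi_j,\qquad\alpha=\sqrt\delta\,\beta(s),\qquad r=\sqrt\delta\,p_j\vartheta/l,\qquad X=x_j+l\xi\int_0^s\beta .$$
Outside the slots put $\alpha=0$. Then
$$X'=\alpha\xi/r,\qquad|X-x_j|\le l,\qquad r|\alpha'|h\le\mu\delta,\qquad r\le\sqrt\delta\,\vartheta/l .$$

Set $Q=\alpha^2\xi^2\tau_X\rho_h$ and $Y=Q-\rho_h*R$. We claim that
$$\|[Y]\|_1\le C\mu\delta. \tag{3.4}$$
Indeed, $[Q]$ is the average of $\sum_j\delta p_j\xi_j^2\tau_{X_j(s)}\rho_h$ against $\beta(s)^2ds$. Fix $s$ and a kept grid square $U$, on which $[\Pi R]=c$. The terms belonging to $U$ sum to $c\,\tau_y\sum_j|U_j|\tau_{x_j}\rho_h$, for a single $y$ with $|y|\le l$. This is within $C\mu|c||U|$ of $c\,\tau_y(\rho_h*1_U)$ in $L^1$. The latter is within $C|c|q(l+h)\le C\mu|c||U|$ of $c1_U$. Summing over $U$ gives $\|[Q]-[\Pi R]\|_1\le C\mu\delta$, and (3.4) follows.

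Let $Z$ be the time primitive of $Y-[Y]$ which vanishes at the ends of the cell. Then $\|Z\|_{W^{2,1}}\le C\vartheta\delta h^{-2}$.

*Step 3: the perturbation.* On each slot put $f_r(x)=r^{-2}f(\bar\xi x/r)$ and $m=f_r-\rho_h$. The function $m$ is even and has mean zero. For small $\vartheta$ it is supported in $B_h$. Thus $\Gamma=(\pi\bar x)^{-1}*m$ satisfies $\partial\Gamma=m$, and $|\Gamma|\le Ch^2|x|^{-3}$ for $|x|\ge2h$. With Young's inequality on $B_{2h}$, this gives $\|\Gamma\|_1\le Ch$. Define
$$w=\mathbb P(r\alpha\xi\,\tau_Xm)-\mathbb P\partial Z .$$
For real $m$ we have $\xi(\xi\cdot\nabla m)=\partial(\xi^2m)+\frac12\nabla m$. Using $X'=\alpha\xi/r$, we obtain
$$\partial_tw+\mathbb P\partial\big(\alpha^2\xi^2\tau_Xf_r-r\alpha'\xi\,\tau_X\Gamma-\rho_h*R-[Y]\big)=0 .$$
Therefore $(u+w,R')$ is a subsolution, where
$$R'=(R-\rho_h*R)-[Y]-r\alpha'\xi\,\tau_X\Gamma+\big(\alpha^2\xi^2\tau_Xf_r-w^2\big)-2uw .$$
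The field $w$ is continuous for $\|\cdot\|_*$ and vanishes at the ends of every cell. All terms of $R'$ after the first range over compact subsets of $L^1$. So the new subsolution is regular.

*Step 4: estimates.* The main part of $w$ is
$$w_0=\mathbb P(r\alpha\xi\,\tau_Xf_r)=\alpha r^{-1}\xi\,W\big(\bar\xi(\cdot-X)/r\big).$$
As $\vartheta\to0$ we have, uniformly on $J$, $\|w-w_0\|_*\to0$ and $\|w_0\|_{3/2}=\alpha r^{1/3}\|W\|_{3/2}\to0$. By (3.3),
$$\|w_0\|_2^2\le(1+\mu)\delta,\qquad\|\operatorname{curl}w_0\|_1\le C\sqrt{\delta/\mu},\qquad\|\alpha^2\xi^2\tau_Xf_r-w_0^2\|_1\le8\mu\delta .$$
Together with (3.2) and (3.4), these give $\|R'\|_1\le C\mu\delta+o(1)$. Choose $C_0$ large and then $\vartheta$ small. ∎

The next lemma adds energy at negligible cost in vorticity.

**Lemma 6 (swirls).** *Let $(u,R)$ be a regular subsolution on an open interval $I$. Let $e>E(u)$ and $\eta>0$ be continuous on $I$. There is a regular subsolution $(u+w,R')$ with*
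$$|E(u+w)-e|+\|R'-R\|_1+\|\operatorname{curl}w\|_1+\|w\|_{3/2}+\|uw\|_1\le\eta .$$

*Proof.* Let $\Phi=\frac i2(\Psi_1-\Psi_\ell)\in C_c^\infty$ and $\phi=\partial\Phi$. By (2.6), $\phi$ is divergence-free with radial vorticity $G_\ell-G_1$. It is therefore a steady Euler flow.

As $\ell\to0$, $\|\operatorname{curl}\phi\|_1$ stays bounded, while $\|\phi\|_2\to\infty$ because a point vortex has infinite energy. After normalising, we have $\|\phi\|_2=1$ with $\|\operatorname{curl}\phi\|_1$ as small as we wish. Replacing $\Phi$ by $\Phi(\cdot/r)$ preserves these two norms and makes $\|\Phi\|_1$ and $\|\phi\|_{3/2}$ arbitrarily small.

For real $a\in C_c^\infty(I)$, the pair $(u+a\phi,\ R-a'\Phi-2au\phi)$ is a regular subsolution. By (3.1) and (3.2), its energy is arbitrarily close to $E(u)+a^2$, and the other four errors are arbitrarily small.

Choose $a_j\in C_c^\infty(I)$ with locally finite supports and $|\sum a_j^2-(e-E(u))|\le\eta/2$. Add fields $a_j\phi_j$ one after another, with errors whose sum is at most $\eta/2$. ∎

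**Proposition 7.** *Let $(\tilde u,\tilde R)$ be a regular subsolution on an open interval $I$. Let $\delta,g,\eta>0$ and $e$ be continuous on $I$, with*
$$\|\tilde R\|_1\le\delta,\qquad E(\tilde u)+\delta+g\le e .$$
*There is a regular subsolution $(u,0)$ on $I$ such that, for an absolute constant $C_*$,*
$$E(u)=e,\qquad\|u-\tilde u\|_{3/2}\le\eta,\qquad\|\omega-\tilde\omega\|_1\le C_*\big(\sqrt\delta+\delta/\sqrt g\big).$$

*Proof.* Replacing $g$ by $\min(g,\delta)$, we may assume $g\le\delta$. Put $g_k=4^{-k}g$. For $k\ge1$ we construct regular subsolutions with
$$\|R_k\|_1\le g_k/4,\qquad|E(u_k)-(e-g_k)|\le g_k/4. \tag{3.5}$$
In the step producing $u_k$, both lemmas are used with tolerance $2^{-k-2}\min(\eta,\,g_k/100,\,\sqrt{g_k})$.

First apply Lemma 5 to $(\tilde u,\tilde R)$ with $\kappa=g/(32\delta)$. The new stress has norm at most $g_1/8$, and by (3.1) the new energy is below $e-g_1$. Lemma 6 with target $e-g_1$ then gives (3.5) for $k=1$. The vorticity changes by at most $C\delta/\sqrt g$.

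Given $(u_k,R_k)$, apply Lemma 5 with $g_k/4$ in place of $\delta$ and with $\kappa=1/8$. The new stress has norm at most $g_{k+1}/8$. The new energy is at most $e-\frac34g_k+\frac9{32}g_k$ plus twice the tolerance, which is below $e-g_{k+1}$. Lemma 6 with target $e-g_{k+1}$ gives (3.5) for $k+1$.

By Lemma 5, (3.1) and (3.5),
$$\|u_{k+1}-u_k\|_*\le C\sqrt{g_k}.$$
Hence $u_k-\tilde u$ converges for $\|\cdot\|_*$, locally uniformly in time, while $\|R_k\|_1\to0$. The limit solves the Euler equations, and (3.1) gives $E(u)=\lim E(u_k)=e$. The two bounds follow by summation. ∎

## 4. Proof of Theorems A and B

Let $\mathcal S$ be the set of subsolutions on $[0,\infty)$ with
$$u(0)=u_0,\qquad\mathcal E\le0,\qquad\limsup_{t\to0}\|\omega(t)\|_1\le M .$$
Its elements with $R=0$ are exactly the admissible vortex-sheet solutions. Lemma 2, applied to the classical solutions with data $\rho_{1/n}*u_0$, gives an element $(u_*,R_*)\in\mathcal S$ with $\|\omega_*\|_1\le M$. Define
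$$T_*=\inf\{t:\ E(u(t))<0\text{ for some }(u,R)\in\mathcal S\}.$$

**Proof of Theorem B(a).** For $t<T_*$, every element of $\mathcal S$ has $E(u)=0$, and hence $R=0$. By Lemma 1, the average of two elements $u_1,u_2$ has energy $-\frac14\|u_1-u_2\|_2^2$ at such times. So all elements agree with $u_*$ for $t<T_*$, and by weak continuity also at $T_*$.

The Navier–Stokes solutions satisfy $\|\omega^\nu\|_1\le M$ and $E(u^\nu(t))=-2\nu\int_0^t\|\nabla u^\nu\|_2^2\le0$. They obey (2.1) and (2.2) with $R=0$, up to the terms $\nu\langle u^\nu,\Delta\phi\rangle$ and $2\nu\langle u^\nu,\Delta\sigma\rangle$. These terms vanish as $\nu\to0$, so the proof of Lemma 2 applies and every limit lies in $\mathcal S$. For $t<T_*$, (2.5) gives strong convergence. ∎

The main step towards part (b) is to find spare energy much larger than the square of the stress.

**Proposition 8.** *Let $T_*<\infty$ and $\varepsilon>0$. There is $(\tilde u,\tilde R)\in\mathcal S$ which is regular with smooth values on $(T_*,\infty)$ and satisfies $\|\tilde\omega\|_1\le M+\varepsilon/2$. Moreover, there are positive continuous functions $\delta,g$ on some interval $(T_*,T_0]$ with*
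$$\|\tilde R\|_1\le\delta,\qquad E(\tilde u)+\delta+g\le0,\qquad\delta+\delta^2/g\to0\ \text{ as }t\downarrow T_* .$$

*Proof.* Suppose first that $E(u_*(T_*))=-d_*<0$. Restart $u_*$ at $T_*$, and then smooth it with tolerance $\gamma=\min(d_*/4,\,\varepsilon/2,\,t-T_*)$. This gives $\tilde{\mathcal E}\le\gamma-d_*$. Take
$$g=d_*/2,\qquad\delta=2\gamma-d_*-E(\tilde u)\ge\gamma .$$
Lower semicontinuity of $E(\tilde u)$ gives $\delta\to0$, and the other properties are immediate.

From now on suppose that $E(u_*(T_*))=0$.

*Step 1: a continuous energy deficit.* There are $t_n\downarrow T_*$ and elements $u_n$ of $\mathcal S$ with $E(u_n(t_n))<0$. Restart $u_n$ at $t_n$. Then $\mathcal E_n\le E(u_n(t_n))$ after $t_n$, and $M_n=\sup_t\|\omega_n\|_1$ is finite.

Mix the $u_n$ with positive weights $\lambda_n$ satisfying $\sum\lambda_n\le1$ and $\sum\lambda_nM_n\le\varepsilon/8$, giving the remaining weight to $u_*$. The mixture lies in $\mathcal S$ by dominated convergence, and
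$$\mathcal E(t)\le-\gamma_0(t),\qquad\gamma_0(t)=\sum_{t_n<t}\lambda_n|E(u_n(t_n))| .$$
Smooth it after $T_*$ with tolerance $\min(\gamma_0/2,\,\varepsilon/8,\,t-T_*)$. We obtain $(\hat u,\hat R)\in\mathcal S$ with $\|\hat\omega\|_1\le M+\varepsilon/4$. The deficit $d=-E(\hat u)$ is positive and continuous on $(T_*,\infty)$. By lower semicontinuity of $E(\hat u)$, it tends to $0$ at $T_*$.

*Step 2: stopping times.* Fix $k_0\ge2$ so large that $d$ takes the value $2^{1-k_0}$. For $k\ge k_0-1$, let $s_k$ be the first time at which $d=2^{-k}$. Then $s_k$ decreases strictly to $T_*$.

Let $\hat u_k$ agree with $\hat u$ up to $s_k$ and be the classical solution afterwards. It lies in $\mathcal S$, and its total energy is $-2^{-k}$ after $s_k$. For $k\ge k_0$ put
$$\Delta_k=\sup\{\|\hat u_j(t)-\hat u(t)\|_2^2:\ j\ge k_0,\ t\le s_{k-1}\}.$$
We claim that $\Delta_k\downarrow0$. Let $w_n$ be any elements of $\mathcal S$ and let $t_n'\downarrow T_*$. By (2.1), $w_n(t_n')\rightharpoonup u_*(T_*)$. By (2.2) and $E(u_*(T_*))=0$,
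$$\limsup_n\|w_n(t_n')-\sigma\|_2\le\|u_*(T_*)-\sigma\|_2 .$$
So the convergence is strong, which proves the claim.

*Step 3: the weights.* With the convention $1/0=\infty$, define
$$N_{k_0}=\min(1,1/\Delta_{k_0}),\qquad N_{k+1}=\min(\tfrac32N_k,\,1/\Delta_{k+1}),\qquad\theta_k=2^{-k}N_k .$$
Then $N_k$ is non-decreasing and tends to infinity. Also $N_k\Delta_k\le1$ and $\sum_{j\ge k}\theta_j\le4\theta_k\le1$.

Mix the $\hat u_k$, $k\ge k_0$, with weights $\theta_k$, giving the remaining weight to $\hat u$. The result $(u,R)$ satisfies $\|\omega(t)\|_1\le\sup_{s\le t}\|\hat\omega(s)\|_1$. It lies in $\mathcal S$ and is strongly continuous on $(T_*,\infty)$.

On $[s_k,s_{k-1}]$, all constituents have deficit at most $2^{1-k}$, and only those with $j\ge k$ differ from $\hat u$. The variance in Lemma 1 is at most the second moment about $\hat u$. Thus, on this interval,
$$-E(u)\le2^{1-k}+4\theta_k\Delta_k\le6\cdot2^{-k},\qquad\mathcal E\le-\theta_k2^{-k}=-4^{-k}N_k .$$

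Put $T_0=s_{k_0-1}$. Let $g$ be affine on each $[s_k,s_{k-1}]$ with $g(s_{k-1})=4^{-k-1}N_k$, and constant after $T_0$. On $[s_k,s_{k-1}]$ we have $4^{-k-2}N_k\le g\le4^{-k-1}N_k$. Hence $\mathcal E\le-4g$ on $(T_*,\infty)$.

Smooth $u$ after $T_*$ with tolerance $\min(g,\,\varepsilon/4,\,t-T_*)$, and put $\delta=-E(\tilde u)-g$. Then $\tilde{\mathcal E}\le-3g$, so $\|\tilde R\|_1\le\delta-2g$. In particular $\delta>0$. On $[s_k,s_{k-1}]$,
$$\delta\le6\cdot2^{-k},\qquad\delta^2/g\le576/N_k .$$
Both bounds tend to zero as $k\to\infty$. ∎

**Proof of Theorem B(b).** Take $\tilde u,\delta,g$ from Proposition 8 and put $T_2=T_*+\varepsilon$. Choose $T_1\in(T_*,\min(T_0,T_2))$ such that $C_*(\sqrt\delta+\delta/\sqrt g)\le\varepsilon/2$ on $(T_*,T_1]$. After $T_1$, replace $(\tilde u,\tilde R)$ by the classical solution with zero stress.

For kind (i), take $I=(T_*,\infty)$ and $e=0$, and keep $\delta,g$ constant after $T_1$.

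For kind (ii), take $I=(T_*,T_2)$ and $e=0$ on $(T_*,T_1]$. On $[T_1,T_2)$ put $\lambda=(T_2-t)/(T_2-T_1)$ and
$$\delta=\lambda\delta(T_1),\qquad g=\lambda g(T_1),\qquad e=(1-\lambda)E(\tilde u(T_1)).$$

In both cases Proposition 7 applies. Choose $\eta$ tending to zero at the finite endpoints of $I$, and extend the resulting $u$ by $\tilde u$ outside $I$. The identity
$$\|v\|_2^2=\|\tilde v\|_2^2+e-E(\tilde u)-2\langle\sigma,u-\tilde u\rangle$$
shows that $v$ is bounded near those endpoints, so $u-\tilde u\rightharpoonup0$ there. Since $\tilde R=0$ outside $I$, $u$ solves the Euler equations on $[0,\infty)$.

We have $\|\omega-\tilde\omega\|_1\le\varepsilon/2$, and this norm tends to zero at the finite endpoints of $I$. Hence $u$ is an admissible vortex-sheet solution satisfying (1.1). In case (ii), $\omega$ and $E(u)$ are continuous at $T_2$, and therefore so is $v$.

Finally, $u(t)\ne\tilde u(t)$ on $I$, because their energies differ. Since $\eta$ can be arbitrarily small, we obtain infinitely many solutions. ∎

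**Proof of Theorem A.** For the first assertion, take $u_*$ if $T_*=\infty$, and a solution of kind (i) otherwise.

For the second, consider solutions with datum $u_0$, with $\|\omega\|_1\le M$ and non-increasing energy, defined on $[0,\infty)$ or on some $[0,T]$ with $T\ge0$. Order them by extension. The union of a chain with bounded domain extends to the endpoint by (2.1), and lower semicontinuity preserves both properties. By Zorn's lemma there is a maximal solution.

If it is global, we are done. Otherwise it ends at some time $T$. By maximality and Theorem B(a), the datum $u(T)$ has $T_*=0$. Theorem B(b)(i) continues the solution with constant energy and with (1.1). ∎

**Remark 9.** For any $u_0$, smooth $u_*$ after time $0$ with tolerance $\gamma=\min(t,\varepsilon/2)$. Put $\delta=g=2\gamma-E(\tilde u)$, which is positive and tends to $0$ as $t\to0$. Continue classically after a small time $T_1$, taper $\delta=g$ to zero as in (ii), and apply Proposition 7 with $e=E(\tilde u)+2\delta$. This gives all the conclusions of Li's theorem, without compact support and with $E(u)\le\varepsilon$.

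## 5. Proof of Theorem C

### The sufficient conditions

Suppose $|\omega_0(B_r(x_0))|\ge cr^\gamma$ for all small $r$. For almost every $r$, Stokes' formula gives
$$|\omega_0(B_r(x_0))|\le\int_{\partial B_r(x_0)}|u_0-a|+Cr^2\|\nabla a\|_\infty .$$
Averaging over $r\in(\varrho/2,\varrho)$ yields $\varrho^\gamma\le C\|u_0-a\|_2+C\varrho^2\|\nabla a\|_\infty$. Take $\varrho$ to be a small multiple of $(1+\|\nabla a\|_\infty)^{-1/(2-\gamma)}$. This proves (1.2) with $A=\gamma/(2-\gamma)$.

Next let $|\omega_0|(K)>0$, where $K$ has upper box dimension less than $\alpha$, and let $\alpha<\gamma<2$. By covering, the set of $x\in K$ with $|\omega_0|(B_{2^{-n}}(x))<2^{-n\gamma}$ has $|\omega_0|$-measure at most $C2^{-n(\gamma-\alpha)}$. By Borel–Cantelli, $\liminf_{r\to0}r^{-\gamma}|\omega_0|(B_r(x))>0$ for $|\omega_0|$-almost every $x\in K$. The Besicovitch differentiation theorem gives $|\omega_0(B_r(x))|/|\omega_0|(B_r(x))\to1$ for $|\omega_0|$-almost every $x$. Hence a suitable $x_0$ exists.

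### Condition (1.2) implies $T_*=0$

Put $N=32A+72$. For $\eta\in(0,1)$, use (2.8) to choose a mollification $a_\eta=\rho_r*u_0$ with $\|a_\eta-u_0\|_2^2\le\eta$ and $-\eta\le E(a_\eta)\le0$. Let $\mathcal C_\eta$ be the set of subsolutions on $[0,\infty)$ with smooth values such that
$$u(0)=a_\eta,\qquad\mathcal E\le\eta,\qquad\|\omega(t)\|_1\le M+t .$$
For these put $d=\eta-E(u)$, so that $d\ge0$ and $\|R\|_1\le d$.

Say that a time $T$ is **reached** if some element of $\mathcal C_\eta$ has $d(t)\ge T^N$ at some $t\le T$. Continuing classically from $t$, we then have an element with $d(T)\ge T^N$.

**Lemma 10.** *There is $t_0\in(0,1)$, independent of $\eta$, with the following property. If $T\le t_0$, $\eta\le T^N$, and $s=T^{1+1/N}$ is reached, then $T$ is reached.*

The lemma implies the theorem. Put $t_{j+1}=t_j^{1+1/N}$ and fix $j$. For $k>j$ take $\eta=t_k^N$. Then $t_k$ is reached, since $d(0)\ge\eta$. By the lemma, so are $t_{k-1},\dots,t_j$. Letting $k\to\infty$ in Lemma 2, we obtain an element of $\mathcal S$ with $E(u(t_j))\le-t_j^N$. Thus $T_*\le t_j$ for every $j$, and $T_*=0$.

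*Proof of Lemma 10.* Constants may depend on $u_0$, $\sigma$ and $N$, and $T$ is taken small. Elements of $\mathcal C_\eta$ satisfy $\|v\|_2\le C$ on $[0,1]$. Suppose that $T$ is not reached. Then
$$0\le d<T^N\quad\text{on }[0,T]\text{ for every element of }\mathcal C_\eta. \tag{5.1}$$
Put $\ell=T^{N/4}$, $u_\ell=\rho_\ell*u$ and $\Lambda(t)=\|\bar\partial u_\ell(t)\|_\infty$.

*Step 1: the strain is small on average.* Take an element with $d(s)\ge s^N$. We redefine it after time $s$ by a force that works against the largest strain.

Divide $[s,T]$ into short intervals and define a continuous function $b$ with $b(s)=s^N$ as follows. On the interval starting at $t'$, let $b'=(\Lambda(t')-1)_+\,b$. If $\Lambda(t')\le1$, put $R=0$ on this interval. Otherwise choose a point $x'$ and $|\zeta|=1$ with $\bar\partial u_\ell(t',x')=\zeta\Lambda(t')$, and put
$$R=-\tfrac12\,b\,\zeta\,\tau_{x'}\rho_\ell .$$
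Solve the forced equation on the interval and pass to the next one. When $b$ reaches $T^N$, or at time $T$, freeze $b$ and switch the force off for good.

We have $\|R\|_1\le1$ and $\|\partial R\|_2\le C\ell^{-2}$. The usual $L^2$ estimate and the equation therefore bound $\|\partial_t\bar\partial u_\ell\|_\infty$ on $[s,T]$ independently of the subdivision. Choose the subdivision so fine that $\bar\partial u_\ell$ changes by at most $1$ on each interval.

Then (2.4) gives $d'\ge b'$. Hence, after time $s$,
$$d\ge b,\qquad\mathcal E\le\eta-b/2\le\eta-s^N/2 .$$
Also, $\|\omega\|_1$ grows after time $s$ at rate at most $CT^N\ell^{-2}\le\frac12$. So $(u,R)\in\mathcal C_\eta$, and (5.1) shows that $b<T^N$ on $[s,T]$. Since $b'/b\ge\Lambda-2$ and $T^N/s^N=1/T$,
$$\int_s^T\Lambda\,dt\le1+\log(1/T). \tag{5.2}$$

*Step 2: there is little energy below scale $\ell$.* Let $\theta=c_1s^{N+1}/\ell$, with $c_1>0$ small. Apply Lemma 3 on $[0,T]$ with
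$$\psi_1=\theta\min\big(1,(t-s)_+/s\big),\qquad\psi_0=1-\psi_1,\qquad\ell_1=\ell,\qquad\ell_0=0,$$
and continue classically after $T$. Nothing changes before time $s$. On $[s,T]$, the total energy increases by at most $Cc_1s^N\le s^N/2$, and $\|\omega\|_1$ increases by at most $(t-s)/2$. Thus $(\tilde u,\tilde R)\in\mathcal C_\eta$.

On $[2s,T]$ the kernel equals $(1-\theta)\delta_0+\theta\rho_\ell$, up to a term of mass $O(\theta\ell^2)$. By (5.1), (2.8) and Jensen's inequality,
$$T^N\ge E(u)-E(\tilde u)\ge\tfrac\theta2\|u-u_\ell\|_2^2-C\theta\ell^2 .$$
Since $s\ge T^2$, we get $\|u-u_\ell\|_2^2\le C\ell T^{-3}$. In particular,
$$\|u-u_\ell\|_2\le\kappa:=\ell^{1/2}T^{-2}\quad\text{on }[2s,T]. \tag{5.3}$$
Note that $T^N\le\kappa\le1$ and $\ell/s\le\kappa$.

*Step 3: a comparison flow.* For small $T$ we have $2s\le T/2$. By (5.2) there is $T'\in[T/2,T]$ with $\Lambda(T')\le CT^{-1}\log(1/T)$. Let $W$ be the classical solution on $[0,T']$ with $W(T')=u_\ell(T')$, and put $w=\rho_\ell*W$.

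By the Calderón–Zygmund inequality, each of $\|\partial a\|_q$ and $\|\bar\partial a\|_q$ controls $\|\nabla a\|_q$ for $1<q<\infty$. Take $p=2N^2$. Interpolating with $\|\bar\partial u_\ell\|_2\le C/\ell$ gives, at time $T'$,
$$\|\operatorname{curl}W\|_1+\|\operatorname{curl}W\|_p\le\Omega:=CT^{-1}\log(1/T)\,\ell^{-2/p}.$$
These norms are conserved. Hence on all of $[0,T']$ we have $\|\nabla W\|_q\le C\Omega$ for $q=2,4,p$, and $\|\nabla w\|_\infty\le C\ell^{-2/p}\Omega$. Since $\ell^{-4/p}=T^{-1/(2N)}$,
$$\|\nabla W\|_2+\|\nabla W\|_4+\|\nabla w\|_\infty\le1/s. \tag{5.4}$$

The error of $w$ is $F=\partial_tw+\mathbb P\partial(w^2)=-\mathbb P\partial(\rho_\ell*(W^2)-w^2)$. Putting the derivative on a kernel in (2.7), as in [CET], gives
$$\|F\|_2\le C\ell\|\nabla W\|_4^2\le C\kappa/s .$$
Let $z=u-w$. Then $\|z\|_2\le C$ on $[0,T']$, and $\|z(T')\|_2\le\kappa+\ell/s\le2\kappa$.

*Step 4: backward stability.* By (5.1), $\|R\|_1$ and the oscillation of $E(u)$ on $[0,T]$ are at most $T^N$. Integrating (2.3) from $t$ to $T'$ therefore gives
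$$\|z(t)\|_2^2\le C\kappa/s+2\int_t^{T'}|\langle z^2,\bar\partial w\rangle|\,dt' .$$
On $[0,2s]$ the integrand is at most $\|z\|_2^2/s$, by (5.4).

On $[2s,T']$ put $y=u_\ell-w$. Then $\|z-y\|_2\le\kappa$ by (5.3). Since $\langle y^2,\bar\partial y\rangle=0$, we have $\langle y^2,\bar\partial w\rangle=\langle y^2,\bar\partial u_\ell\rangle$. Hence
$$|\langle z^2,\bar\partial w\rangle|\le\Lambda\|y\|_2^2+C\kappa/s\le2\Lambda\big(\|z\|_2^2+\kappa^2\big)+C\kappa/s .$$
Gronwall's lemma and (5.2) now give
$$\|z(0)\|_2^2\le C\kappa s^{-1}\exp\Big(4+4\int_s^T\Lambda\,dt\Big)\le CT^{N/8-8}=CT^{4A+1}.$$
Since $\|a_\eta-u_0\|_2^2\le\eta\le T^N$, it follows that $\|u_0-w(0)\|_2^2\le CT^{4A+1}$.

On the other hand, $\|\nabla w(0)\|_\infty\le T^{-2}$, so (1.2) gives $\|u_0-w(0)\|_2^2\ge c'T^{4A}$ with $c'>0$. This is a contradiction for small $T$. ∎
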